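\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\tr}{{\rm Tr}\,}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}

\begin{document}

\begin{center}
{\Large\bf Superfluidity and singular diamagnetism\\[1mm]
for an interacting lattice Bose gas}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
We consider hard-core bosons on the cubic lattice, at half filling and in an
external magnetic field. At low temperature we prove that the free energy cost
of an arbitrary field is comparable to its London energy, uniformly in the
volume. It follows that the gas is a superfluid and that it expels weak fields.
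At every positive temperature, the superfluid density is at least the smallest
condensate density of a translation invariant equilibrium state. In the
condensed phase a constant field $B$ raises the free energy per site by an
amount of order $|B|\ln(1/|B|)$. We also show that this is the largest order
possible for a lattice gas.

\tableofcontents

\section{Introduction and results}

A condensed Bose gas is expected to resist a vector potential. If the potential
is a twist of the boundary conditions, this resistance is superfluidity. If it
generates a magnetic field, it leads to vortices and to the Meissner effect. The
question is whether these properties can be derived, in the thermodynamic limit,
from a Hamiltonian with a short range interaction.

For perfect gases the magnetic response is well understood. Briet, Cornean and
Louis \cite{BCL} proved that, for fugacities in the unit disk, all derivatives
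of the pressure with respect to the field have thermodynamic limits. For the
condensed perfect gas, Schafroth \cite{Sc} found that the magnetization jumps at
zero field.

For interacting gases, condensation is known in some cases. Dyson, Lieb and
Simon \cite{DLS} proved it for hard-core lattice bosons at half filling; see
\cite{KLS,ALSSY} for extensions. A recent preprint \cite{OAI} states it for
dilute hard spheres. These theorems concern the gas without a field, and they do
not bound its response from below. Superfluidity was proved in the
Gross--Pitaevskii limit \cite{LSY}, where the interaction is scaled with the
number of particles. The Meissner effect was obtained for a mean field model in
\cite{BP}, and was deduced in \cite{Se} from assumptions on the long range order
of the state in the field. At fixed density and fixed short range interaction,
the only lower bound we know is the diamagnetic inequality, which says that a
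field does not lower the free energy.

We answer the question for the model of \cite{DLS}. Section 3 takes the magnetic phase from
the regularized expansion of \cite{BCL}, which builds on \cite{CN}. There one never
estimates the vector potential, which grows with the volume. One factors out the
magnetic phase, so that only fluxes and covariant differences remain, and one
dominates the resulting kernels by their zero field versions. In \cite{BCL} this
is done for the one particle semigroup. We use a similar domination for the covariance of the boson
field, in a suitably chosen state.

We now fix the setting. Let $L\geq4$ be even and let
$\Lambda_L=\{0,\dots,L-1\}^3$, regarded as a torus. The $3L^2$ edges which join
opposite faces of the cube form the {\it seam}. Each site carries the space
$\C^2$ and a hard-core annihilation operator $b_x$. Thus $b_x^2=0$,
$b_x^*b_x+b_xb_x^*=1$, and operators at different sites commute. A {\it gauge
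field} is a real function $A(x,y)=-A(y,x)$ on oriented edges. Its circulation
$dA(p)$ around a plaquette $p$ is the flux through $p$. The Hamiltonian is
\begin{equation}\label{ham}
H_L(A)=-\frac12\sum_{\langle x,y\rangle}
\left(e^{iA(x,y)}b_x^*b_y+e^{-iA(x,y)}b_y^*b_x\right),
\end{equation}
where each edge is counted once. The chemical potential is zero, which means
half filling. Put
$$F[H]:=-\beta^{-1}\ln\tr e^{-\beta H},\qquad F_L(\beta,A):=F[H_L(A)].$$
For $\beta=\infty$ these are ground state energies.

For $u:\Lambda_L\to\C$ let $D_Au(x,y):=u(x)-e^{iA(x,y)}u(y)$, and define
\begin{equation}\label{london}
Q_A(u):=\sum_{\langle x,y\rangle}|D_Au(x,y)|^2,\qquad
\cE_L(A):=\min_{|u|\equiv1}Q_A(u).
\end{equation}
We call $\cE_L(A)$ the London energy of $A$. The first result holds at finite
volume, with no restriction on the field.

\begin{theorem}\label{finite}
There are numerical constants $c,C>0$ such that for all $\beta\in[60,\infty]$,
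all even $L\geq4$ and all gauge fields $A$,
\begin{equation}\label{main}
c\,\cE_L(A)-C\ \leq\ F_L(\beta,A)-F_L(\beta,0)\ \leq\ \frac14\,\cE_L(A).
\end{equation}
\end{theorem}

Two fields are of special interest when $L\to\infty$. The twist $A^\theta$, with
$0<|\theta|\leq\pi$, equals $\theta/L$ on the edges $(x,x+{\bf e}_1)$ and
vanishes in the other two directions. Following \cite{FBJ}, the superfluid
density is
\begin{equation}\label{rhos}
\rho_s(\beta,\theta):=\liminf_{L\to\infty}\frac{2}{\theta^2L}
\left(F_L(\beta,A^\theta)-F_L(\beta,0)\right).
\end{equation}
The constant field $B{\bf e}_3$ is described by the magnetic phase
\begin{equation}\label{phase}
\phi(x,y):=\tfrac12(x_1y_2-x_2y_1).
\end{equation}
We let $A^B(x,y):=B\phi(x,y)$ off the seam and $A^B:=0$ on it, and we set
$$f(\beta,B):=\lim_{L\to\infty}L^{-3}F_L(\beta,A^B).$$
The limit exists because cutting a cube into smaller cubes changes the
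Hamiltonian by a surface term, and translated cubes are gauge equivalent. It is
even in $B$, by complex conjugation.

We also need the condensate density at zero field. Let $\bar b_\xi$ be the
average of $b_x$ over a cube of side $\xi$. For $\beta<\infty$ define
\begin{equation}\label{n0}
n_0(\beta):=\inf_\nu\ \lim_{\xi\to\infty}\nu(\bar b_\xi^*\,\bar b_\xi),
\end{equation}
where $\nu$ runs over the translation invariant $\beta$-KMS states of the model
on $\Z^3$ with $A=0$. The limit exists by the mean ergodic theorem.

\begin{theorem}\label{infinite}
{\rm (i)} For every $0<\beta<\infty$ and $0<|\theta|\leq\pi$,
\begin{equation}\label{bounds}
\rho_s(\beta,\theta)\geq n_0(\beta),\qquad
\liminf_{B\to0}\frac{f(\beta,B)-f(\beta,0)}{|B|\ln(1/|B|)}\geq
\frac{n_0(\beta)}4 .
\end{equation}
{\rm (ii)} There is a numerical constant $c_0>0$ such that $n_0(\beta)\geq c_0$
for $60\leq\beta<\infty$. At $\beta=\infty$, \eqref{bounds} holds with $c_0$ in
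place of $n_0(\beta)$.
\end{theorem}

Thus condensation implies superfluidity in this model at every temperature. The
first inequality in \eqref{bounds} is what one would guess by combining
Josephson's formal relation \cite{Jo} with the infrared bound. The second one
exhibits the logarithmic energy of vortex lines. The next theorem shows that its
order is the right one.

\begin{theorem}\label{upper}
Let $\Lambda\subset\Z^3$ be finite and let $a_x$ be fermion or hard-core boson
operators. Consider
$$H(B)=\sum_{x\neq y}t(x,y)e^{iB\phi(x,y)}a_x^*a_y+V,$$
where $t$ is Hermitian, $\sum_y|t(x,y)|\,|x-y|^2\leq t_2$ for all $x$, and
$V=V^*$ commutes with every $a_x^*a_x$. There is a numerical constant $C$ such
that for all $\beta\in(0,\infty]$, $B_0\in\R$ and $0<|B|\leq1/2$,
$$\big|F[H(B_0+B)]-F[H(B_0)]\big|\leq C\,t_2\,|\Lambda|\,|B|\ln(1/|B|).$$
\end{theorem}

At low temperature $f(\beta,B)-f(\beta,0)$ is therefore of exact order
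$|B|\ln(1/|B|)$, and the mean magnetization $-(f(\beta,B)-f(\beta,0))/B$
diverges as $B\to0$. In particular the logarithm in Theorem \ref{upper} cannot
be removed. This is a many body effect: for one particle in a constant field,
the spectral edges are Lipschitz in $B$ \cite{Be,CP}.

Our lower bounds use reflection positivity, so they do not cover other fillings
or the continuum. We have not optimized the threshold $\beta=60$, and we do not
determine the limit of the quotient in \eqref{bounds}.

\subsection{Relation with the Meissner effect}

Give the particles a charge $e>0$, apply a field $B_{\rm ext}{\bf e}_3$, and
treat the total field as a classical variable. Remove the seam from \eqref{ham}
and call the resulting free energy $F_L^{\rm free}$. The total free energy is
$${\cal G}_L(A):=F_L^{\rm free}(\beta,A)
+\frac1{2e^2}\sum_p\big(dA(p)-B_p\big)^2 .$$
The sum runs over the plaquettes of the cube. Here $B_p=B_{\rm ext}$ if $p$ is
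horizontal, that is orthogonal to ${\bf e}_3$, and $B_p=0$ otherwise.

\begin{corollary}\label{meissner}
For every $e>0$ there are $B_*,C>0$ with the following property. If
$\beta\in[60,\infty]$ and $|B_{\rm ext}|\leq B_*$, then every $A$ with
${\cal G}_L(A)\leq{\cal G}_L(0)$, and in particular every minimizer, satisfies
$$\sum_p dA(p)^2\leq CL^2 .$$
\end{corollary}

So the field in the sample is at most a surface effect, although the applied
field fills the volume. No ansatz on $A$ is made.

\bigskip

The paper is organized as follows. Section 2 constructs a state which obeys an
infrared bound in any field, and proves Theorem \ref{finite}. Section 3 uses the
magnetic phase to compare different fields, and proves Theorem \ref{upper}. In
Section 4 we relate the state of Section 2 to the infinite volume equilibrium
states. Section 5 contains the proofs of Theorem \ref{infinite} and Corollary
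\ref{meissner}.

\section{Infrared bounds in a magnetic field}

Write $b_x=X_x+iY_x$ with $X_x,Y_x$ self-adjoint. Then $X_x^2=Y_x^2=1/4$ and
$X_xY_x=-Y_xX_x$. For $v:\Lambda_L\to\C$ put
$$S(v):=\sum_x\big({\rm Re}\,v(x)\,X_x+{\rm Im}\,v(x)\,Y_x\big).$$
For a density matrix $\rho$ we write $\rho(T)=\tr\rho T$, and
$$m_\rho(x):=\rho(b_x),\qquad
\cF_A(\rho):=\rho(H_L(A))+\beta^{-1}\tr\rho\ln\rho .$$
Then $|m_\rho|\leq1/2$ and $\rho(S(v))={\rm Re}\langle v,m_\rho\rangle$.

If $|u|\equiv1$, the unitary $U_u:=\prod_xu(x)^{b_x^*b_x}$ satisfies
$U_u^*b_xU_u=u(x)b_x$. Hence
\begin{equation}\label{gauge}
U_u^*H_L(A)U_u=H_L(A^u),\qquad
e^{iA^u(x,y)}:=\overline{u(x)}\,e^{iA(x,y)}u(y).
\end{equation}
Throughout this section $\beta<\infty$, until the last line of the proof of
Theorem \ref{finite}.

\subsection{Gaussian domination}

The next two statements adapt the Gaussian domination of \cite{FSS,DLS}. Gauge
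fields were treated by reflection in \cite{BFS,Li}.

\begin{lemma}\label{rp}
Let $P,P',C_j,C_j'$ be real symmetric matrices of the same size and let
$h_j\in\R$. Put
$z(P,C):=\tr\exp\big(P\otimes1+1\otimes P-\sum_j(C_j\otimes1-1\otimes
C_j)^2\big)$. Then
$$\tr\exp\Big(P\otimes1+1\otimes P'-\sum_j(C_j\otimes1-1\otimes C_j'-h_j)^2\Big)
\leq\sqrt{z(P,C)\,z(P',C')}.$$
\end{lemma}

\begin{proof}
Use the Trotter formula with $n$ steps. Write each square as
$e^{-T^2/n}=\E\,e^{i\zeta T\sqrt{2/n}}$, with independent standard real Gaussian
variables $\zeta$. Since all matrices are real, the approximant of the left side
equals $\E\big[e^{i\chi}\,t(P,C)\,\overline{t(P',C')}\big]$, where $\chi$ is
real and
$$t(P,C):=\tr\prod_{k=1}^n\Big(e^{P/n}\prod_je^{i\zeta_{k,j}C_j\sqrt{2/n}}\Big).$$
The approximant of $z(P,C)$ is $\E|t(P,C)|^2$. Apply the Cauchy--Schwarz
inequality and let $n\to\infty$.
\end{proof}

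\begin{theorem}\label{gd}
For every gauge field $A$ and every density matrix $\rho$,
\begin{equation}\label{GL}
\cF_A(\rho)\geq F_L(\beta,0)+\tfrac12\,Q_A(m_\rho).
\end{equation}
\end{theorem}

\begin{proof}
Choose at each site a basis in which $X_x$ and $Y_x$ are real, namely one half
of the first and third Pauli matrices. Let $s_x:=(X_x,Y_x)$ and let $O_\alpha$
be the rotation of $\R^2\simeq\C$ by the angle $\alpha$. For an $\R^2$-valued
function $h$ on edges, set
$$H(A,h):=\frac12\sum_{\langle x,y\rangle}
\big|s_x-O_{A(x,y)}s_y-h(x,y)\big|^2,\qquad Z(A,h):=\tr e^{-\beta H(A,h)}.$$
Here $|\cdot|^2$ is the sum of the squares of the two components, and it is
invariant under rotations. In particular an edge can be reversed by putting
$h(y,x)=-O_{A(y,x)}h(x,y)$. Expanding the squares gives
\begin{equation}\label{expand}
H(A,h)=H_L(A)-S(D_A^*h)+\tfrac12\|h\|^2+\tfrac32L^3 .
\end{equation}

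We claim that $Z(A,h)\leq Z(0,0)$. The function $Z$ is periodic in $A$ and tends
to zero as $h\to\infty$, so it has a maximum. Call an edge trivial if
$e^{iA}=1$ and $h=0$ on it. Among the maximizers choose one with the largest
number of trivial edges, and suppose that some edge is not trivial. Cut the
torus into two mirror halves by a pair of planes, one of which bisects this
edge. Apply Lemma \ref{rp}, with the $C_j$ and $C_j'$ given by the components of
$\sqrt{\beta/2}\,s_x$ and $\sqrt{\beta/2}\,O_{A(x,y)}s_y$ on the cut edges
$(x,y)$. By rotation invariance we obtain
$$Z(A,h)^2\leq Z(A',h')\,Z(A'',h'').$$
The data $(A',h')$ and $(A'',h'')$ are the symmetric extensions of the data in
the two halves, and all cut edges are trivial for them. Both are maximizers.
Together they have more than twice as many trivial edges as $(A,h)$, which is a
contradiction. This proves the claim.

The claim, \eqref{expand} and the Gibbs variational principle give
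$$\cF_A(\rho)-{\rm Re}\langle h,D_Am_\rho\rangle+\tfrac12\|h\|^2\geq
F_L(\beta,0).$$
Take $h=D_Am_\rho$.
\end{proof}

\subsection{A self-consistent state}

Inequality \eqref{GL} is useful only for states with $m_\rho\neq0$. The Gibbs
state has $m_\rho=0$, because the particle number is conserved. Its long range
order need not even survive in a field \cite{Mo}. We therefore use another
state, obtained by optimizing over a source, in the spirit of the approximating
Hamiltonian method \cite{Bo}. The second order condition at the optimum will
serve as an infrared bound.

For $\mu>0$ let $K:=D_A^*D_A+\mu$. Let $G_\mu:=(-\Delta+\mu)^{-1}$ be its
inverse at $A=0$. Expanding $K^{-1}$ in powers of the hopping term gives the
diamagnetic estimate
\begin{equation}\label{diam}
|K^{-1}(x,y)|\leq G_\mu(x,y).
\end{equation}

\begin{theorem}\label{state}
Let $\lambda>1$ and $\mu>0$. Let $A$ be a gauge field and $W$ a self-adjoint
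operator. There is $g:\Lambda_L\to\C$ such that the Gibbs state $\rho$ of
$H_*:=H_L(A)+W-S(g)$ and the function $m:=m_\rho$ satisfy
\begin{equation}\label{selfc}
g=\lambda^{-1}Km
\end{equation}
and
\begin{equation}\label{cost}
F[H_L(A)+W]-F_L(\beta,0)\geq\rho(W)+\frac{1-\lambda^{-1}}2\,Q_A(m)
-\frac{\mu L^3}8 .
\end{equation}
Moreover, for every $v$, with $T:=S(v)$ and
$\gamma:=\langle|v|,G_\mu|v|\rangle$,
\begin{equation}\label{ir}
\rho(T^2)-\rho(T)^2\leq\frac{\lambda\gamma}\beta
+\frac12\sqrt{\lambda\gamma\;\rho\big([T,[H_*,T]]\big)} .
\end{equation}
\end{theorem}

\begin{proof}
The smooth function
$$\Phi(g):=-F[H_L(A)+W-S(g)]-\frac\lambda2\langle g,K^{-1}g\rangle$$
tends to $-\infty$ at infinity. Let $g$ be a maximizer. The first derivative of
$\Phi$ vanishes at $g$, which gives $m=\lambda K^{-1}g$. This is \eqref{selfc}.
Since $F[H_*]=\cF_A(\rho)+\rho(W)-{\rm Re}\langle g,m\rangle$, we get
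$$F[H_L(A)+W]=-\Phi(0)\geq-\Phi(g)
=\cF_A(\rho)+\rho(W)-\frac1{2\lambda}\langle m,Km\rangle .$$
Now \eqref{cost} follows from \eqref{GL} and $|m|\leq1/2$.

For \eqref{ir} we use a form of the Falk--Bruch inequality \cite{FB,DLS}. Let
$E_j$ be the eigenvalues of $H_*$ and $p_j$ their Gibbs weights. Let $T_{jk}$ be
the matrix elements of $T-\rho(T)$ in an eigenbasis. Put
$$w_{jk}:=\tfrac12(p_j+p_k)|T_{jk}|^2,\qquad
s_{jk}:=\tfrac\beta2|E_j-E_k| .$$
Then, omitting the indices,
$$\rho(T^2)-\rho(T)^2=\sum w,\qquad
\rho\big([T,[H_*,T]]\big)=\frac4\beta\sum w\,s\tanh s .$$
The second derivative of $\Phi$ at $g$ in the direction $v$ is not positive.
Together with \eqref{diam} this says that
$$\beta\sum w\,\frac{\tanh s}s\leq\lambda\langle v,K^{-1}v\rangle
\leq\lambda\gamma .$$
Finally $1\leq s^{-1}\tanh s+\tanh s$. Sum this against $w$ and apply the
Cauchy--Schwarz inequality to $\sum w\tanh s$.
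\end{proof}

If $\mu\leq2$, then \eqref{selfc} gives
\begin{equation}\label{gbound}
|g(x)|\leq(6+\mu)|m(x)|+3\leq7 .
\end{equation}
At low temperature, $m$ stays away from zero at every site and in every field.

\begin{lemma}\label{point}
There is a numerical $L_0$ such that the following holds. Let $L\geq L_0$,
$\beta\geq60$, $\lambda=1.03$ and $\mu=200L^{-3}$. Suppose that
$$\big\|[X_x,[W,X_x]]+[Y_x,[W,Y_x]]\big\|\leq0.01\quad\hbox{for all }x.$$
Then the function $m$ of Theorem \ref{state} satisfies $|m(x)|\geq m_0:=1/200$
for all $x$.
\end{lemma}

\begin{proof}
Let $\epsilon(k):=2\sum_j(1-\cos k_j)$. In the Fourier sum for $G_\mu(x,x)$ the
zero mode contributes $1/200$. The other modes are bounded by a Riemann sum
which converges to Watson's integral \cite{Wa},
$$\int_{[-\pi,\pi]^3}\frac{dk}{(2\pi)^3\epsilon(k)}=0.2527\ldots$$
Hence for large $L$ we have $\mu\leq2$, $G_\mu(x,x)\leq0.26$ and
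$\lambda G_\mu(x,x)\leq0.27$.

Let $\kappa$ be the sum of $\rho([T,[H_*,T]])$ over $T=X_x$ and $T=Y_x$. Adding
\eqref{ir} for these two operators, we obtain
\begin{equation}\label{sumrule}
\tfrac12-|m(x)|^2\leq0.54\,\beta^{-1}+\sqrt{0.135\,\kappa}.
\end{equation}
Put $J:=\sum_{y\sim x}e^{iA(x,y)}b_y$. Since $[X_x,[X_x,Y_x]]=Y_x$ and
$[Y_x,[Y_x,X_x]]=X_x$,
$$\kappa\leq\tfrac12\,\rho(b_x^*J+b_xJ^*)+|g(x)||m(x)|+0.01 .$$
The phases in $J$ are removed by a gauge transformation at the six neighbors of
$x$. Then $J$ is the lowering operator for the sum of six spins $1/2$, so
$\|J\|^2=12$. Also $(b_x^*J+b_xJ^*)^2=b_x^*b_xJJ^*+b_xb_x^*J^*J$ has norm
$\|J\|^2$. With \eqref{gbound} this gives
$\kappa\leq\sqrt3+7|m(x)|+0.01$.

If $|m(x)|\leq1/200$, then $\kappa\leq1.7771$ and the right side of
\eqref{sumrule} is less than $0.009+0.49$. The left side is larger than
$0.4999$, a contradiction.
\end{proof}

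\subsection{Proof of Theorem \ref{finite}}

For $m=|m|u$ with $|u|\equiv1$, we will repeatedly use the inequality
\begin{equation}\label{polar}
|D_Am(x,y)|^2\geq|m(x)||m(y)|\,|D_Au(x,y)|^2 .
\end{equation}
Let $L\geq L_0$ and take $W=0$ in Lemma \ref{point}. Then
$Q_A(m)\geq m_0^2\,\cE_L(A)$, and \eqref{cost} gives
$$F_L(\beta,A)-F_L(\beta,0)\geq\frac{1-1.03^{-1}}2\,m_0^2\,\cE_L(A)-25 .$$
If $L<L_0$, the left side is nonnegative by \eqref{GL}, while
$\cE_L(A)\leq12L_0^3$. Enlarging the additive constant, we get the lower bound
for all $L$.

For the upper bound let $u$ be a minimizer in \eqref{london}. Use the Gibbs
state $\rho_0$ of $H_L(0)$ as a trial state for $H_L(A^u)$. The numbers
$\rho_0(b_x^*b_y)$ are real and at most $1/2$, so
$$F_L(\beta,A)-F_L(\beta,0)\leq\frac12\sum_{\langle x,y\rangle}
\big(1-\cos A^u(x,y)\big)=\frac14\,Q_A(u).$$
The constants do not depend on $\beta$, so we may let $\beta\to\infty$ at fixed
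$L$. \qed

\section{Regularization by the magnetic phase}

We use the phase in two ways. Averaging over gauge transformations produces the
phase of a constant field in the whole volume, up to a small real factor. A
single gauge transformation replaces any gauge field, near a given point, by
fluxes through small loops.

\subsection{Proof of Theorem \ref{upper}}

For one particle, Cornean and Purice \cite{CP} compare two fields by means of a
positive kernel containing the magnetic phase. Here the kernel must be an
average of gauge transformations, in order to leave $V$ unchanged. This
requirement produces the logarithm.

Write $x_\perp=x_1+ix_2$ and consider
$$\Gamma(x,y):=e^{iB\phi(x,y)}\,e^{-|B||x_\perp-y_\perp|^2/4}.$$
For $B>0$ this equals
$e^{-B|x_\perp|^2/4}\,e^{B\overline{x_\perp}y_\perp/2}\,e^{-B|y_\perp|^2/4}$,
which is positive semidefinite. The same follows for $B<0$ by conjugation. Let
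$\psi$ be a centered, circularly symmetric complex Gaussian field with
$\E\,\overline{\psi(x)}\psi(y)=\Gamma(x,y)$, and let $u:=\psi/|\psi|$.

Fix $x\neq y$ and put $\delta:=1-|\Gamma(x,y)|^2\leq|B||x-y|^2$. We can write
$$\psi(y)=e^{iB\phi(x,y)}\big(\sqrt{1-\delta}\,\psi(x)+\sqrt\delta\,\psi'\big),$$
where $\psi(x)$ and $\psi'$ are independent standard complex Gaussian variables.
Their joint law is invariant under conjugation, so
$$\E\,\overline{u(x)}u(y)=e^{iB\phi(x,y)}k(x,y),\qquad k(x,y)\in[-1,1].$$
If $\delta=0$ then $k=1$. Otherwise we use
$\big|z/|z|-z'/|z'|\big|\leq2|z-z'|/|z|$ and the fact that
$\sigma:=|\psi'|^2/|\psi(x)|^2$ has the density $(1+\sigma)^{-2}$. This gives
\begin{align*}
2(1-k(x,y))&=\E\big|u(x)-e^{-iB\phi(x,y)}u(y)\big|^2\\
&\leq8\delta^2+\E\min(4,8\delta\sigma)
=8\delta^2+8\delta\ln\big(1+\tfrac1{2\delta}\big).
\end{align*}
The function $\delta\ln(e/\delta)$ increases on $(0,1]$, and $|x-y|\geq1$.
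Treating the cases $|B||x-y|^2\leq1$ and $|B||x-y|^2>1$ separately, we obtain
\begin{equation}\label{kest}
1-k(x,y)\leq C\,|x-y|^2\,|B|\ln(1/|B|).
\end{equation}

Let $U_u:=\prod_xu(x)^{a_x^*a_x}$, which commutes with $V$. Then
$$\bar H:=\E\,U_u^*H(B_0)U_u
=\sum_{x\neq y}t(x,y)k(x,y)e^{i(B_0+B)\phi(x,y)}a_x^*a_y+V .$$
The map $H\mapsto F[H]$ is concave and unitarily invariant. Hence
$$F[H(B_0)]\leq F[\bar H]\leq F[H(B_0+B)]+\sum_{x\neq y}|t(x,y)|(1-k(x,y)).$$
Insert \eqref{kest}. The opposite inequality follows on replacing $(B_0,B)$ by
$(B_0+B,-B)$. \qed

\subsection{Local removal of the phase}

For $2N+1<L$, let $\Lambda(x,N)$ be the cube $x+[-N,N]^3$ in the torus. We say
that $A$ is {\it $N$-flat at $x$} if the flux through each plaquette of this
cube is within $1/N$ of $2\pi\Z$.

\begin{lemma}\label{flat}
If $A$ is $N$-flat at $x$, there is a gauge transformation $u$ such that
$|e^{iA^u(y,z)}-1|\leq|y-x|_1/N$ on every edge $(y,z)$ of $\Lambda(x,N)$.
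\end{lemma}

\begin{proof}
Let $\phi_A(x,y)$ be the sum of $A$ along the path from $x$ to $y$ which moves
in the directions $1,2,3$ in this order. Put $u(y):=e^{-i\phi_A(x,y)}$ in the
cube and $u:=1$ outside. Then, modulo $2\pi$,
$$A^u(y,z)=\phi_A(x,y)+A(y,z)-\phi_A(x,z).$$
This is the flux through the loop $x\to y\to z\to x$, the lattice version of the
flux through a triangle in \cite{BCL}. The loop bounds a strip of at most
$|y-x|_1$ plaquettes.
\end{proof}

\section{Large volume behavior of the condensate}

We use two standard facts about finite range quantum spin systems
\cite[Theorems 5.3.15, 6.2.4 and 6.2.42]{BR}. First, a state $\nu$ is
$\beta$-KMS if and only if
\begin{equation}\label{eeb}
\beta\,\nu(T^*[H,T])\geq\nu(T^*T)\ln\frac{\nu(T^*T)}{\nu(TT^*)}
\end{equation}
for all local $T$. Finite volume Gibbs states also satisfy \eqref{eeb}, and the
right side is lower semicontinuous in $\nu$. Second, a translation invariant KMS
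state minimizes the free energy density.

Let $\bar X_{x,\xi}$ and $\bar Y_{x,\xi}$ be the averages of $X$ and $Y$ over
$x+\{0,\dots,\xi-1\}^3$, and put
$M_{x,\xi}:=\bar X_{x,\xi}^2+\bar Y_{x,\xi}^2$. Since
$\|M_{0,\xi}-\bar b_\xi^*\bar b_\xi\|=O(\xi^{-3})$, we may use $M_{0,\xi}$ in
\eqref{n0}.

The next theorem replaces Lemma \ref{point} at general temperatures. It says
that $|m|$ can be small only where $m$ pays a fixed amount of energy.

\begin{theorem}\label{dich}
Let $\beta<\infty$, $\lambda>1$, and $r>0$ with $r^2<n_0(\beta)$. There is an
integer $N$ with the following property. Let $L>2N+1$, let $A$ be any gauge
field, and let $m$ be given by Theorem \ref{state} with $W=0$ and
$\mu=L^{-5/2}$. If $A$ is $N$-flat at $x$ and $|m(x)|<r$, then
\begin{equation}\label{local}
\sum_{\langle y,z\rangle\subset\Lambda(x,N)}|D_Am(y,z)|^2\geq\frac1N .
\end{equation}
Consequently, the number of such sites $x$ is at most $N(2N+1)^3Q_A(m)$.
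\end{theorem}

\begin{proof}
Suppose that there is a counterexample $L_N,A_N,\rho_N,g_N,m_N$ for every $N$.
The statement of Theorem \ref{state} is covariant under translations and gauge
transformations. By Lemma \ref{flat} we may thus assume that $x=0$ and that
$e^{iA_N}\to1$ on every fixed edge of $\Z^3$. Pass to a subsequence along which
$\rho_N$ converges on local observables to a state $\nu$.

Since \eqref{local} fails, $D_{A_N}m_N\to0$ on every fixed edge. Therefore
$\nu(b_y)=m_\infty$ does not depend on $y$, and $|m_\infty|\leq r$. By
\eqref{selfc}, $g_N\to0$ at every fixed site. So for local $T$ the commutator
$[H_*,T]$ converges in norm to its value without field and source. Passing to
the limit in \eqref{eeb}, we see that $\nu$ is a $\beta$-KMS state of the zero
field model.

Fix $y$ and $\xi$, and apply \eqref{ir} to $T=\bar X_{y,\xi}$ and
$T=\bar Y_{y,\xi}$. By \eqref{gbound} the double commutators have norm at most
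$C\xi^{-3}$. Let $v_\xi$ be $\xi^{-3}$ times the indicator function of a cube of
side $\xi$. The zero mode contributes $L_N^{-1/2}$ to $\gamma$, so
$$\limsup_{N\to\infty}\gamma\leq\gamma_\xi:=\int_{[-\pi,\pi]^3}
\frac{|\hat v_\xi(k)|^2}{\epsilon(k)}\frac{dk}{(2\pi)^3}.$$
By dominated convergence, $\gamma_\xi\to0$ as $\xi\to\infty$. It follows that
$$\nu(M_{y,\xi})\leq r^2+\eta(\xi),\qquad\lim_{\xi\to\infty}\eta(\xi)=0,$$
with $\eta$ independent of $y$.

Average $\nu$ over the translations in large cubes and take a limit point. The
KMS states form a closed convex set, so we get a translation invariant
$\beta$-KMS state which satisfies the same bound. Its condensate density is at
most $r^2<n_0(\beta)$, a contradiction. The last assertion holds because an edge
lies in at most $(2N+1)^3$ cubes $\Lambda(x,N)$.
\end{proof}

The bound of \cite{DLS} concerns the periodic Gibbs state. To use Theorem
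\ref{dich} we need condensation in every translation invariant equilibrium
state.

\begin{lemma}\label{allstates}
If $60\leq\beta<\infty$, then $n_0(\beta)\geq m_0^2/2$.
\end{lemma}

\begin{proof}
Let $\nu$ be a translation invariant $\beta$-KMS state and fix $\xi$. Take $A=0$
and $W:=\varepsilon\sum_{x\in\Lambda_L}M_{x,\xi}$. For $\varepsilon>0$ small,
depending only on $\xi$, Lemma \ref{point} applies. Let $\rho$ and $m$ be as in
that lemma, and let $\bar m(x)$ be the average of $m$ over
$x+\{0,\dots,\xi-1\}^3$. We have $\|m-\bar m\|^2\leq C_\xi Q_0(m)$, and hence
$$\rho(W)\geq\varepsilon\|\bar m\|^2\geq
\varepsilon\big(\tfrac12m_0^2L^3-C_\xi Q_0(m)\big).$$
Decrease $\varepsilon$ until $\varepsilon C_\xi\leq(1-\lambda^{-1})/2$. Then
\eqref{cost} gives
$$F[H_L(0)+W]-F_L(\beta,0)\geq\tfrac12\varepsilon m_0^2L^3-25 .$$
Now use the restriction of $\nu$ to $\Lambda_L$ as a trial state. Since $\nu$
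minimizes the free energy density,
$$F[H_L(0)+W]-F_L(\beta,0)\leq\varepsilon L^3\nu(M_{0,\xi})+o(L^3).$$
Thus $\nu(M_{0,\xi})\geq m_0^2/2$ for every $\xi$.
\end{proof}

\section{Thermodynamic limit for the magnetic response}

It remains to bound $Q_A(m)$ from below when $|m|\geq r$ at most sites. Write
$m=|m|u$ with $|u|\equiv1$, choosing $u$ arbitrarily where $m=0$. Let
$\alpha(x,y)\in[-\pi,\pi]$ be an antisymmetric choice of the angles $A^u(x,y)$.
Given $r>0$ and $0<\delta<1$, call an edge {\it good} if $|m|\geq r$ at both
ends and $|\alpha|\leq\delta$. By \eqref{polar},
\begin{equation}\label{good}
|D_Am|^2\geq r^2(1-\delta^2/12)\,\alpha^2\quad\hbox{on good edges}.
\end{equation}
Every other edge either touches a site with $|m|<r$, or satisfies
$|D_Am|^2\geq4r^2\delta^2/\pi^2$. Therefore
\begin{equation}\label{bad}
\#\{\hbox{edges which are not good}\}\leq
C_{r,\delta}\,Q_A(m)+6\,\#\{x:|m(x)|<r\}.
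\end{equation}

The following lemma is a lattice version of the vortex ball construction of
Jerrard \cite{Je} and Sandier \cite{Sa}. We include the proof.

\begin{lemma}\label{vortex}
Let $r,\tau>0$ and $0<\varepsilon<1$. For $B>0$ put $\ell:=\ln(1/B)$ and
$R:=\lceil\ell B^{-1/2}\rceil$. Let $\Sigma=\{0,\dots,R\}^2$ carry a gauge field
with flux $B$ through every plaquette, and let $Q_\Sigma$ be the form
\eqref{london} on the edges of $\Sigma$. If $B$ is small enough, then every
$m:\Sigma\to\C$ satisfies
\begin{equation}\label{vb}
Q_\Sigma(m)+\tau\,\#\{x\in\Sigma:|m(x)|<r\}\geq(1-\varepsilon)\,r^2\,\ell^3/2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the left side is at most $r^2\ell^3$. Fix $\delta\in(0,1)$
with $\delta^2/12<\varepsilon/2$. Below, $o(1)$ refers to $B\to0$ and is uniform
in $m$.

Call a plaquette good if its four edges are good, and bad otherwise. By
\eqref{bad} there are $O(\ell^3)$ bad plaquettes. We have
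$d\alpha(p)=B-2\pi n_p$ with $n_p\in\Z$, and $n_p=0$ if $p$ is good.

We interpolate $\alpha$ to a vector field $j$ on $[0,R]^2$. In each plaquette,
$j_1$ is independent of $x_1$, affine in $x_2$, and equal to $\alpha$ on the two
edges parallel to ${\bf e}_1$. The component $j_2$ is defined in the same way.
Tangential components are continuous across edges, and
${\rm curl}\,j=d\alpha(p)$ on $p$. Let $\Omega$ be the union of the good
plaquettes. By convexity and \eqref{good},
\begin{equation}\label{jen}
I:=\int_\Omega|j|^2\leq\sum_{\rm good\ edges}\alpha^2\leq
\frac{Q_\Sigma(m)}{r^2(1-\delta^2/12)}\leq2\ell^3 .
\end{equation}

Cover each bad plaquette by its circumscribed closed disc. Whenever two discs
meet, replace them by a disc which contains both and whose radius is the sum of
their radii. This gives disjoint discs of total radius $O(\ell^3)$. Now dilate
all discs about their centers at the rate $ds=s\,dt$, where $s$ is the radius,
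and merge them in the same way whenever they touch. Stop at the time
$$t_*:=\ln(B^{-1/2}\ell^{-5})=(1-o(1))\,\ell/2 .$$
The final total radius is $O(B^{-1/2}\ell^{-2})$. The annuli swept out are
disjoint and avoid the bad plaquettes.

Let $D\subset[0,R]^2$ be a disc of radius $s$ which occurs in this process, and
let $n(D):=\sum_{p\subset D}n_p$. Stokes' theorem gives
$\oint_{\partial D}j=\pi Bs^2-2\pi n(D)$, and $Bs^2=o(1)$. Since $n(D)$ is an
integer, the Cauchy--Schwarz inequality yields
$$s\int_{\partial D}|j|^2\geq2\pi(1-o(1))\,|n(D)| .$$
Integrate over $t$, and use that $n$ is additive under merging. For each final
disc $D\subset[0,R]^2$ we obtain
\begin{equation}\label{ball}
\int_{D\cap\Omega}|j|^2\geq2\pi(1-o(1))\,|n(D)|\,t_* .
\end{equation}

Next we count the vortices. Consider the squares $\Sigma_a:=[a,R-a]^2$ with
$0<a<R\ell^{-1/2}$. The values of $a$ for which $\partial\Sigma_a$ meets a final
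disc form a set of measure $O(R\ell^{-3})$. For all other $a$ we have
$\partial\Sigma_a\subset\Omega$. By \eqref{jen}, one of these satisfies
$\int_{\partial\Sigma_a}|j|^2\leq4\ell^{7/2}/R$, and so
$|\oint_{\partial\Sigma_a}j|\leq4\ell^{7/4}$. Summing over the final discs
inside this square, we get
$$2\pi\sum_{D\subset\Sigma_a}n(D)=B|\Sigma_a|-\oint_{\partial\Sigma_a}j
=(1+o(1))\,\ell^2 .$$
With \eqref{ball} this gives $I\geq(1-o(1))\ell^3/2$. Now \eqref{vb} follows
from \eqref{jen}.
\end{proof}

\subsection{The proof of Theorem \ref{infinite}}

(i) If $n_0(\beta)=0$, both bounds follow from \eqref{GL}. Otherwise fix $r>0$
with $r^2<n_0(\beta)$ and fix $\lambda>1$. Take $N$ from Theorem \ref{dich} and
put $C_1:=N(2N+1)^3$. With $\mu=L^{-5/2}$, \eqref{cost} reads
\begin{equation}\label{cost2}
F_L(\beta,A)-F_L(\beta,0)\geq\frac{1-\lambda^{-1}}2\,Q_A(m)-\frac{\sqrt L}8 .
\end{equation}

First let $A=A^\theta$. The upper bound in \eqref{main} was proved for every
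$\beta$. It shows that the left side of \eqref{cost2} is at most $\theta^2L/4$,
so $Q_A(m)=O(L)$. All fluxes vanish, so Theorem \ref{dich} and \eqref{bad} show
that only $O(L)$ edges fail to be good. Hence all but $O(L)$ of the $L^2$ closed
lines parallel to ${\bf e}_1$ consist of good edges. On each line
$\sum\alpha\equiv\theta$ modulo $2\pi$, and therefore
$\sum\alpha^2\geq\theta^2/L$. By \eqref{good},
$$Q_A(m)\geq r^2(1-\delta^2/12)\,\theta^2\,(L-O(1)).$$
Thus $\rho_s(\beta,\theta)\geq(1-\lambda^{-1})(1-\delta^2/12)r^2$. Let
$\delta\to0$, $\lambda\to\infty$ and $r^2\to n_0(\beta)$.

Now let $A=A^B$ with $0<B\leq1/N$. This field is $N$-flat except at $O(L^2)$
sites near the seam. Theorem \ref{dich} gives
$$\#\{x:|m(x)|<r\}\leq C_1Q_A(m)+O(L^2),$$
where $C_1$ does not depend on $B$. The horizontal layers of the cube contain
$L\lfloor L/(R+1)\rfloor^2$ disjoint copies of $\Sigma$. Fix $\varepsilon$ and
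apply Lemma \ref{vortex} to each copy, with $\tau=\varepsilon/C_1$. For small
$B$ we obtain
$$(1+\varepsilon)\,Q_A(m)+O(L^2)\geq(1-\varepsilon)\,r^2\,\frac{\ell^3}2\,
L\Big\lfloor\frac L{R+1}\Big\rfloor^2 .$$
Insert this in \eqref{cost2}, divide by $L^3$ and let $L\to\infty$. Since
$\ell^3/(R+1)^2=(1+o(1))B\ln(1/B)$ and $f$ is even,
$$\liminf_{B\to0}\frac{f(\beta,B)-f(\beta,0)}{|B|\ln(1/|B|)}\geq
(1-\lambda^{-1})\,\frac{1-\varepsilon}{1+\varepsilon}\;\frac{r^2}4 .$$
Let $\varepsilon\to0$, $\lambda\to\infty$ and $r^2\to n_0(\beta)$.

(ii) For finite $\beta$ this is Lemma \ref{allstates}. For $\beta=\infty$ we use
Theorem \ref{finite}. The inequality $|1-e^{i\alpha}|\geq2|\alpha|/\pi$, summed
over lines as above, gives $\cE_L(A^\theta)\geq4\theta^2L/\pi^2$. Lemma
\ref{vortex} with $r=1$ gives
$$\liminf_{L\to\infty}L^{-3}\cE_L(A^B)\geq\big(\tfrac12-o(1)\big)B\ln(1/B)
\qquad(B\downarrow0).$$
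So we can take $c_0=\min(m_0^2/2,\,8c/\pi^2)$. \qed

\subsection{The proof of Corollary \ref{meissner}}

Extend $A$ by zero to the seam. Restoring the seam changes the free energy by at
most $3L^2/2$. Let $u$ be a minimizer for $\cE_L(A)$ and let $\alpha$ be the
corresponding angles. Write $\sum'$ for the sum over the horizontal plaquettes
of the cube, and put $c_1:=4c/\pi^2$. By Theorem \ref{finite},
\begin{equation}\label{meis}
0\geq{\cal G}_L(A)-{\cal G}_L(0)\geq c_1\sum\alpha^2+\frac1{2e^2}\sum_pdA(p)^2
-\frac{|B_{\rm ext}|}{e^2}\Big|{\sum}'dA(p)\Big|-CL^2 .
\end{equation}
We have $dA(p)=d\alpha(p)+2\pi n_p$ with $n_p\in\Z$. In each layer the sum of
$d\alpha(p)$ reduces to the boundary, so $|\sum'd\alpha(p)|\leq4\pi L^2$. Since
$|n_p|\leq n_p^2$,
$$2\pi|n_p|\leq\frac{(dA(p)-d\alpha(p))^2}{2\pi}\leq
dA(p)^2+2\sum_{\rm edges\ of\ {\it p}}\alpha^2 .$$
Each edge belongs to at most two horizontal plaquettes. Therefore
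$$\Big|{\sum}'dA(p)\Big|\leq4\pi L^2+\sum_pdA(p)^2+4\sum\alpha^2 .$$
Choose $B_*:=\min(1,c_1e^2)/4$. Then \eqref{meis} gives
$\frac1{4e^2}\sum_pdA(p)^2\leq(C+\pi e^{-2})L^2$. \qed

\begin{thebibliography}{ALSSY}

\bibitem[ALSSY]{ALSSY} M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej,
J. Yngvason: Bose--Einstein quantum phase transition in an optical lattice
model. Phys. Rev. A {\bf 70}, 023612 (2004).

\bibitem[Be]{Be} J. Bellissard: Lipshitz continuity of gap boundaries for
Hofstadter-like spectra. Commun. Math. Phys. {\bf 160}, 599 (1994).

\bibitem[Bo]{Bo} N. N. Bogolyubov Jr.: {\it A Method for Studying Model
Hamiltonians}. Pergamon, 1972.

\bibitem[BR]{BR} O. Bratteli, D. W. Robinson: {\it Operator Algebras and Quantum
Statistical Mechanics 2}, second edition. Springer, 1997.

\bibitem[BCL]{BCL} P. Briet, H. D. Cornean, D. Louis: Diamagnetic expansions for
perfect quantum gases. J. Math. Phys. {\bf 47}, 083511 (2006).

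\bibitem[BP]{BP} J.-B. Bru, W. de Siqueira Pedra: Microscopic foundations of the
Mei{\ss}ner effect: thermodynamic aspects. Rev. Math. Phys. {\bf 25}, 1350011
(2013).

\bibitem[BFS]{BFS} D. Brydges, J. Fr\"ohlich, E. Seiler: On the construction of
quantized gauge fields I. Ann. Phys. {\bf 121}, 227 (1979).

\bibitem[CN]{CN} H. D. Cornean, G. Nenciu: On eigenfunction decay for two
dimensional magnetic Schr\"odinger operators. Commun. Math. Phys. {\bf 192}, 671
(1998).

\bibitem[CP]{CP} H. D. Cornean, R. Purice: Spectral edge regularity of magnetic
Hamiltonians. J. London Math. Soc. {\bf 92}, 89 (2015); arXiv:1406.6624.

\bibitem[DLS]{DLS} F. J. Dyson, E. H. Lieb, B. Simon: Phase transitions in
quantum spin systems with isotropic and nonisotropic interactions. J. Stat.
Phys. {\bf 18}, 335 (1978).

\bibitem[FB]{FB} H. Falk, L. W. Bruch: Susceptibility and fluctuation. Phys.
Rev. {\bf 180}, 442 (1969).

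\bibitem[FBJ]{FBJ} M. E. Fisher, M. N. Barber, D. Jasnow: Helicity modulus,
superfluidity, and scaling in isotropic systems. Phys. Rev. A {\bf 8}, 1111
(1973).

\bibitem[FSS]{FSS} J. Fr\"ohlich, B. Simon, T. Spencer: Infrared bounds, phase
transitions and continuous symmetry breaking. Commun. Math. Phys. {\bf 50}, 79
(1976).

\bibitem[Je]{Je} R. L. Jerrard: Lower bounds for generalized Ginzburg--Landau
functionals. SIAM J. Math. Anal. {\bf 30}, 721 (1999).

\bibitem[Jo]{Jo} B. D. Josephson: Relation between the superfluid density and
order parameter for superfluid He near $T_c$. Phys. Lett. {\bf 21}, 608 (1966).

\bibitem[KLS]{KLS} T. Kennedy, E. H. Lieb, B. S. Shastry: The XY model has
long-range order for all spins and all dimensions greater than one. Phys. Rev.
Lett. {\bf 61}, 2582 (1988).

\bibitem[Li]{Li} E. H. Lieb: Flux phase of the half-filled band. Phys. Rev.
Lett. {\bf 73}, 2158 (1994).

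\bibitem[LSY]{LSY} E. H. Lieb, R. Seiringer, J. Yngvason: Superfluidity in
dilute trapped Bose gases. Phys. Rev. B {\bf 66}, 134529 (2002).

\bibitem[Mo]{Mo} M. A. Moore: Lower critical dimensions for superconducting
long-range order in type-II superconductors. Phys. Rev. B {\bf 45}, 7336 (1992).

\bibitem[OAI]{OAI} OpenAI: Bose--Einstein condensation at positive temperature
in the dilute hard-sphere gas. Preprint, github.com/openai/math (October 2026).

\bibitem[Sa]{Sa} E. Sandier: Lower bounds for the energy of unit vector fields
and applications. J. Funct. Anal. {\bf 152}, 379 (1998).

\bibitem[Sc]{Sc} M. R. Schafroth: Superconductivity of a charged ideal Bose gas.
Phys. Rev. {\bf 100}, 463 (1955).

\bibitem[Se]{Se} G. L. Sewell: Off-diagonal long-range order and the Meissner
effect. J. Stat. Phys. {\bf 61}, 415 (1990).

\bibitem[Wa]{Wa} G. N. Watson: Three triple integrals. Quart. J. Math. {\bf 10},
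266 (1939).

\end{thebibliography}

\end{document}
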